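# The critical temperature of the two-dimensional Ising–Kac model, and locality of the Ising critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical temperature of the Ising model on $\mathbb Z^2$ with a Kac interaction of range $1/\gamma$, up to an error $o(\gamma^2)$. The last term of the expansion is the critical mass of the $\Phi^4_2$ theory. We also prove convergence to $\Phi^4_2$ on the whole plane, both in the one-phase region and at all but countably many points of the coexistence line. The main tool is a new differential inequality that trades a small magnetic field for a small decrease in temperature. It also proves the Ising analogue of Schramm's locality conjecture for all transitive graphs of superlinear growth.

## 1. Results

### The Ising–Kac model

Let $K\ge0$ be a function on $\mathbb R^2$ that is invariant under the symmetries of the square, Lipschitz on a bounded convex set, and zero outside that set. Normalise it by $\int K=1$ and $\int|x|^2K=4$. On $\mathbb Z^2$ put $J(0)=0$ and $J(x)=K(\gamma x)/\sum_{y\ne0}K(\gamma y)$ for $x\neq0$. The Ising–Kac model has weight
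$$\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\sigma_x\sigma_y+b\sum_x\sigma_x\Big).$$
Let $\beta_c(\gamma)$ be its critical inverse temperature. Powers of kernels denote convolution powers. We use the scaling
$$\beta=1+c_\gamma+\gamma^2A,\qquad c_\gamma=\sum_{j\ge1}\frac{J^j(0)}{(1+\gamma^2)^j},\qquad b=\gamma^3h,\qquad \phi_\gamma(f)=\gamma^3\sum_xf(\gamma^2x)\sigma_x .$$
We take $N=\gamma^{-2}$ to be an integer. Otherwise, replace $\gamma$ by $\lfloor\gamma^{-2}\rfloor^{-1/2}=\gamma+O(\gamma^3)$ everywhere except in $J$, which affects none of the estimates.

For $h>0$ the Gibbs state is unique. Put $m_\gamma(A,h)=\gamma^{-1}\langle\sigma_0\rangle$ and $m^*_\gamma(A)=m_\gamma(A,0+)$.

The $\Phi^4_2$ theory is the free field with covariance $(1-\Delta)^{-1}$, perturbed by
$$U(\phi)=\tfrac1{12}:\!\phi^4\!:-\tfrac{A+1}2:\!\phi^2\!:-\,h\phi .$$
Let $P(A,h)$ be its pressure. For $h>0$ let $\mu_{A,h}$ be its infinite-volume measure, and let $\mu_A^+=\lim_{h\downarrow0}\mu_{A,h}$. Put
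$$m(A,h)=\partial_hP,\qquad m^*(A)=m(A,0+),\qquad A_c=\inf\{A:m^*(A)>0\}.$$
The number $A_c$ is finite, by the weak-coupling expansion [GJ] and the existence of a phase transition [GJS]. It does not depend on $K$.

**Theorem 1.** *As $\gamma\to0$,*
$$\beta_c(\gamma)=1+\frac{\gamma^2}{2\pi}\log\frac1\gamma+(C_K+A_c)\gamma^2+o(\gamma^2),$$
*where*
$$C_K=\frac1{4\pi^2}\int_{\mathbb R^2}\Big(\frac{\hat K(\xi)^2}{1-\hat K(\xi)}-\frac{\mathbf 1_{|\xi|\le1}}{|\xi|^2}\Big)d\xi .$$

**Theorem 2.** *Let $A\in\mathbb R$ and $f\in C_c^\infty(\mathbb R^2)$. As $\gamma\to0$, in infinite volume:*

(a) *For every $h>0$, $\langle e^{\phi_\gamma(f)}\rangle\to\mu_{A,h}(e^{\phi(f)})$.*

(b) *$m^*(A-)\le\liminf m^*_\gamma(A)\le\limsup m_\gamma^*(A)\le m^*(A)$.*

(c) *If $m^*$ is continuous at $A$, the plus state at $h=0$ satisfies $\langle e^{\phi_\gamma(f)}\rangle^+\to\mu_A^+(e^{\phi(f)})$. This covers every $A<A_c$ and all but countably many $A\ge A_c$.*

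**Previous results.** Cassandro, Marra and Presutti [CMP1] proved the lower bound $\beta_c\ge1+(\frac1{2\pi}-o(1))\gamma^2\log\gamma^{-1}$. They also proved convergence to $\Phi^4_2$ on the plane for very negative $A$. In the other direction, [CP, BZ] proved $\beta_c\to1$, and [BZ] obtained a small power of $\gamma$ as the error. Sharper upper bounds for special potentials are in [CMP2]. The form of the expansion was studied non-rigorously in [LBB].

On a fixed torus, Mourrat and Weber [MW] proved convergence of the Glauber dynamics, and Hairer and Iberti [HI] proved convergence of the Gibbs measure for every $A$. The three-dimensional dynamics is treated in [GMW]. These finite-volume theorems do not detect the phase transition. To my knowledge, the $\gamma^2$ term of $\beta_c$ was not known for any kernel, and no such convergence theorem covered the two-phase region.

I do not prove that $m^*$ is continuous at $A_c$, so (c) makes no unconditional claim at that point.

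### Locality

Here graphs are infinite, connected, locally finite and vertex-transitive. Let $\beta_c(\Gamma)$ be the critical point of the nearest-neighbour Ising model on $\Gamma$. We write $\Gamma_n\to\Gamma$ if, for each $R$, their rooted balls of radius $R$ are eventually isomorphic.

**Theorem 3.** *If $\Gamma_n\to\Gamma$ and every $\Gamma_n$ has superlinear volume growth, then $\beta_c(\Gamma_n)\to\beta_c(\Gamma)$.*

For Bernoulli percolation this is Schramm's conjecture, proved by Easo and Hutchcroft [EH]. For the Ising model, lower semicontinuity is due to Duminil-Copin and Tassion [DT1], and slabs of $\mathbb Z^d$ are treated in [B, DT2]. I know of no earlier proof of upper semicontinuity in general.

### Method

The magnetisation $M$ in a fixed positive field passes to the limit in both problems. The difficulty is to remove the field uniformly. On every transitive graph, with balls $B_R$, we prove
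$$\partial_bM\le\frac{2}{b^2|B_R|}+\frac R{M^5}\,\partial_\beta M\qquad\text{for all }R\ge1.\tag{1}$$
This runs opposite to the classical bound $\partial_\beta M\le CM\partial_bM$ used in [ABF]. Its proof combines the Lee–Yang theorem with an inequality of Lebowitz [L], the one that underlies positivity of the surface tension [LP].

Inequality (1) degenerates in the Kac limit. To repair it, we attach one auxiliary spin to each macroscopic block. A Harnack inequality for random currents shows that these spins are worth no more than a small change in $A$. This comparison of derivatives is in the spirit of [AG].

## 2. Correlation inequalities

Consider a finite Ising model with pair couplings $\mathcal J_{xy}\ge0$ and fields $b_x\ge0$. We view $b_x$ as a coupling to a ghost vertex $\mathfrak g$ with $\sigma_{\mathfrak g}=1$.

By Griffiths' inequalities, the correlations $\langle\sigma_E\rangle=\langle\prod_{x\in E}\sigma_x\rangle$ are nonnegative and increase with all couplings. By the GHS inequality, the covariance $\langle\sigma_x;\sigma_y\rangle$ decreases with every field. In particular,
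$$\langle\sigma_o;\sigma_x\sigma_y\rangle\le\langle\sigma_o;\sigma_x\rangle+\langle\sigma_o;\sigma_y\rangle,\qquad \sum_xb_x\langle\sigma_o;\sigma_x\rangle\le\langle\sigma_o\rangle.\tag{2}$$
Newman's inequality [N] states that, for odd $k$,
$$\langle\sigma_y\sigma_{x_1}\cdots\sigma_{x_k}\rangle\le\sum_i\langle\sigma_y\sigma_{x_i}\rangle\Big\langle\prod_{j\ne i}\sigma_{x_j}\Big\rangle .\tag{3}$$
Repetitions and the ghost are allowed. Hence $\langle X^{2k}\rangle\le C_k\langle X^2\rangle^k$ for every nonnegative linear combination $X$ of spins. The Griffiths, GHS and Newman inequalities also hold for lattice $\phi^4$ models [SG].

**Lemma 4.**

(a) (Lebowitz) *If a prime denotes a derivative in a direction of increasing fields, then*
$$\big|\langle\sigma_E\rangle\langle\sigma_F\rangle'-\langle\sigma_F\rangle\langle\sigma_E\rangle'\big|\le\langle\sigma_E\sigma_F\rangle'.$$

(b) *If $b_x=hw_x$ with $w_x\ge0$ and $h>0$, then $|\partial_h^2\langle\sigma_o\rangle|\le4\langle\sigma_o\rangle/h^2$.*

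(c) *Let $H_x=\sum_z\mathcal J_{xz}\sigma_z+b_x$ and $e_x=\langle\sigma_xH_x\rangle$. For $y\ne x$, including $y=\mathfrak g$,*
$$(1-e_x)\langle H_x\sigma_y\rangle\le\langle\sigma_x\sigma_y\rangle\le\langle H_x\sigma_y\rangle .$$

*Proof.* (a) Let $\tilde\sigma$ be an independent system with smaller nonnegative fields. Ginibre's inequality gives $\langle(\sigma_E\pm\tilde\sigma_E)(\sigma_F\mp\tilde\sigma_F)\rangle\ge0$. Expand, and let the difference of the fields tend to zero.

(b) Let $\Re h>0$ and $\Re t>0$. The partition function is nonzero, with or without an extra field $t$ at $o$. This follows from the Lee–Yang theorem, together with Hurwitz's theorem if some $w_x$ vanish. So $\langle\sigma_o\rangle$ is analytic in $h$ and differs from $-\coth t$.

These values fill the open left half-plane except for one point. By the open mapping theorem, $\Re\langle\sigma_o\rangle\ge0$. Now apply Carathéodory's coefficient bound on the disc of radius $h$ about $h$.

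(c) Let $\langle\cdot\rangle_\circ$ be the model with $x$ deleted, and write $H=H_x$. Summing over $\sigma_x$ gives
$$\langle H\sigma_y\rangle-\langle\sigma_x\sigma_y\rangle=\frac{\langle\sigma_y(H\cosh H-\sinh H)\rangle_\circ}{\langle\cosh H\rangle_\circ},\qquad e_x=\frac{\langle H\sinh H\rangle_\circ}{\langle\cosh H\rangle_\circ}.$$
The odd function $H\cosh H-\sinh H$ has nonnegative Taylor coefficients and derivative $H\sinh H$. By (3), the first expression lies between $0$ and $e_x\langle\sigma_yH\rangle_\circ\le e_x\langle\sigma_yH\rangle$. ∎

**Lemma 5.** *Let $0<h_1<h_0$, $k_1,k_2>0$ and $a_1=a_0+4k_2h_0^{1/4}$. Let $u(a,h)$ be Lipschitz near $[a_0,a_1]\times[h_1,h_0]$. Suppose that almost everywhere on $\{u\ge u_0\}$,*
$$\partial_hu\le k_1h^{-1/2}+k_2h^{-3/4}\partial_au .$$
*If $u(a_0,h_0)>u_0+2k_1\sqrt{h_0}$, then $u(a_1-4k_2h_1^{1/4},h_1)\ge u_0$.*

*Proof.* Follow the curve $a=a_1-4k_2h^{1/4}$ from $h_0$ down to $h_1$. As long as $u\ge u_0$, we have $du/dh\le k_1h^{-1/2}$. So $u$ drops by at most $2k_1\sqrt{h_0}$. To avoid the exceptional null set, argue on almost every small translate of the curve and use continuity. ∎

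## 3. Proof of Theorem 3

Let $\Gamma$ have degree $D$ and root $o$, and let $b>0$.

**Step 1: the magnetisation in a field is local.** We use an idea of [DM]. Consider the free state on $B_k$. By (2), some sphere of radius $r\in[1,k]$ has $\sum_x\langle\sigma_o;\sigma_x\rangle_{B_k}\le1/(bk)$.

Add a field $2\beta D$ on this sphere. By GHS, $\langle\sigma_o\rangle$ rises by at most $2\beta D/(bk)$. Conditioning on the spins outside $B_r$ shows that the new state dominates plus boundary conditions on $B_r$.

Hence the free and plus states have the same magnetisation $M=M(\beta,b)$, and
$$0\le M-\langle\sigma_o\rangle_{B_k}\le2\beta D/(bk).\tag{4}$$

**Step 2: derivatives.** Let $\langle\cdot\rangle$ be the infinite-volume free state and $G(x,y)=\langle\sigma_x\sigma_y\rangle$. By (2), $M$ is locally Lipschitz, and $G$ is locally Lipschitz in $b$. Almost everywhere,
$$\partial_bM=\sum_x\langle\sigma_o;\sigma_x\rangle,\qquad\partial_bG(x,y)=\sum_z\langle\sigma_z;\sigma_x\sigma_y\rangle,\qquad \partial_\beta M\ge\sum_{\text{edges }xy}\langle\sigma_o;\sigma_x\sigma_y\rangle .$$
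The inequality is Fatou's lemma. For the identities, raise the field only on a finite set $\Lambda$, integrate the derivative, and let $\Lambda\uparrow\Gamma$. The states converge by Griffiths' inequalities, and GHS with (2) gives a summable majorant.

Lemma 4(a) holds in this state, because its finite-difference form passes to the limit. By GHS and Lemma 4(b), integrated in $b$ before taking the limit,
$$\sum_{z\in B_R}\partial_b\langle\sigma_o;\sigma_z\rangle\ge-4M/b^2\quad\text{a.e.}\tag{5}$$

**Step 3: proof of (1), almost everywhere.** Suppose first that $\Gamma$ is unimodular. The mass-transport principle [LyP, §8.2] gives $\sum_{y\sim x}\partial_bG(x,y)\le2\partial_\beta M$.

Apply Lemma 4(a) to $\sigma_o\sigma_x$ and $\sigma_o\sigma_y$. Since $G\ge M^2$, for each edge $xy$ we get
$$|\partial_b\log G(o,x)-\partial_b\log G(o,y)|\le2M^{-4}\partial_\beta M .$$
Sum along a geodesic, using $G(o,o)=1$ and $G\le1$. For $z\in B_R$ this gives
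$$2M\partial_bM+\partial_b\langle\sigma_o;\sigma_z\rangle=\partial_bG(o,z)\le2RM^{-4}\partial_\beta M .$$
Averaging over $z$ and using (5) proves (1).

If $\Gamma$ is not unimodular, its automorphism group has an orbit $O$ of oriented edges whose out-degree and in-degree differ. No edge belongs to $O$ in both orientations. Put $\chi(x)=\langle\sigma_o;\sigma_x\rangle$. Lemma 4(a), applied to the field at $o$, gives $M|\chi(x)-\chi(y)|\le\langle\sigma_o;\sigma_x\sigma_y\rangle$. Therefore
$$\partial_bM=\sum_x\chi(x)\le\Big|\sum_{(x,y)\in O}(\chi(x)-\chi(y))\Big|\le M^{-1}\partial_\beta M,$$
which again implies (1).

**Step 4: conclusion.** By [TT, Corollary 1.5], there is an absolute $c>0$ such that $|B_R|\ge cR^2$ in every transitive graph of superlinear growth. Take $R=\lceil b^{-3/4}\rceil$ in (1), apply Lemma 5, and let its lower endpoint tend to zero. For every such graph, every $u_0>0$ and every $b<1$,
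$$M(\beta,b)>u_0+4c^{-1}\sqrt b\quad\Longrightarrow\quad M(\beta+8u_0^{-5}b^{1/4},0+)\ge u_0 .\tag{6}$$

Let $\beta>\beta_c(\Gamma)$ and $u_0=\frac12M_\Gamma(\beta,0+)$. For each small $b$, (4) shows that the hypothesis of (6) holds in $\Gamma_n$ for large $n$. Letting $b\downarrow0$ gives $\limsup\beta_c(\Gamma_n)\le\beta$.

For the other direction we use [DT1, Theorem 2.1], which holds for all transitive ferromagnetic pair interactions considered here:
$$M(\beta,0+)^2\ge1-\beta_c^2/\beta^2 .\tag{7}$$
If $\beta<\beta_c(\Gamma)$, then (4) and monotonicity in $b$ give $M_{\Gamma_n}(\beta,0+)\to0$. So (7) yields $\liminf\beta_c(\Gamma_n)\ge\beta$. ∎

## 4. The free energy of the Kac model

**Conventions.** We work on the torus $\mathbb T=(\mathbb Z/nN\mathbb Z)^2$, of macroscopic side $n$. We let $n\to\infty$ along the factorials before $\gamma\to0$. All estimates are for small $\gamma$ and $n\ge n_0(\gamma)$, so differences between kernels on $\mathbb T$ and on $\mathbb Z^2$ are negligible.

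Constants depend only on $K$ and on bounds for $|A|$ and $h$. We write $\tilde O(\gamma^a)$ for $O(\gamma^a\log^C\gamma^{-1})$. In this section the field $b_x=\gamma^3h_x$ may depend on $x$, with $h_x\ge0$ bounded. The symbol "const" means a quantity independent of $A$ and $(h_x)$.

### 4.1 The lattice $\phi^4$ model

Let $\varphi$ be the centred Gaussian field on $\mathbb T$ with covariance $(\gamma^4-\Delta)^{-1}$, where $\Delta$ is the nearest-neighbour Laplacian. Its variance is $v=O(\log\gamma^{-1})$. Put
$$\mathcal Z=E\exp\Big(-\gamma^4\sum_xU(\varphi_x)\Big),$$
with Wick constant $v$ and field $h_x$. This is the usual lattice approximation with mesh $\gamma^2$.

We use the following classical facts [GRS1, GRS2]. They concern constant $h\ge0$ in a square of side $L$, with Dirichlet, Neumann or half-Dirichlet boundary conditions. Half-Dirichlet means Dirichlet covariance with the whole-plane Wick ordering.

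- The lattice partition functions converge to the continuum ones as the mesh tends to zero. So do the half-Dirichlet Laplace transforms.
- For all three boundary conditions, the continuum pressures converge to $P(A,h)$ as $L\to\infty$.
- For $f\ge0$, the half-Dirichlet expectations of $e^{\phi(f)}$ increase to $\mu_{A,h}(e^{\phi(f)})<\infty$ as the square increases to $\mathbb R^2$. The limit is translation invariant.

Tile $\mathbb T$ by squares of macroscopic side $L$. As a quadratic form, the periodic covariance lies between the Dirichlet and Neumann covariances of this tiling. Jensen's inequality (conditioning) therefore places $\mathcal Z$ between the corresponding products of partition functions. Hence, for constant $h$,
$$n^{-2}\log\mathcal Z\to P(A,h).\tag{8}$$
Convexity in $A$ now gives $\langle\varphi_x^2\rangle\le v+C$ in the interacting model. By Griffiths' inequality and (3), $\langle\varphi_x^6\rangle=\tilde O(1)$, also for variable $h_x$.

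### 4.2 Kernels

Let $Y=(1-\gamma^{-2}\Delta)^{-1}$ and $y_0=Y(0)=\tilde O(\gamma^2)$. Put $\theta=(1+\gamma^2)^{-1}$ and, for $t\in[0,1]$,
$$J_1=\frac{Y-y_0\delta_0}{1-y_0},\qquad J_t=(1-t)J+tJ_1,\qquad c_t=(1-\theta J_t)^{-1}(0)-1.$$
Each $J_t$ is a symmetric probability kernel vanishing at $0$, and $c_0=c_\gamma$. Write $\hat J_t(\xi)=\sum_xJ_t(x)e^{i\gamma\xi\cdot x}$ for $\xi\in[-\pi/\gamma,\pi/\gamma]^2$. Then
$$\begin{gathered}\|J_t\|_2\le C\gamma,\qquad\|J_t\|_\infty=\tilde O(\gamma^2),\\ \hat J_t=1-|\xi|^2+O(\gamma|\xi|^2+|\xi|^4),\qquad|\hat J_t|\le1-c\min(|\xi|^2,1).\end{gathered}\tag{9}$$
For $J_1$ these follow from its explicit symbol. For $J$, the expansion is Taylor's formula with Riemann-sum errors $O(\gamma)$. Away from $\xi=0$, the last bound holds because $\hat J\to\hat K$ locally uniformly, while summation by parts gives $|\hat J|\le C/|\xi|$.

Fourier inversion and (9) give, on $\mathbb Z^2$,
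$$\|J_t^k\|_\infty\le C\gamma^2/k\quad(k\ge2),\qquad J^N(x)\ge c\gamma^4\quad(|x|\le3N).\tag{10}$$
For the second bound, $\hat J(\gamma p)^N\to e^{-|p|^2}$ in $L^1$, so the rescaled kernel $\gamma^{-4}J^N$ converges uniformly to a Gaussian. The first bound gives $0\le c_t\le C\gamma^2\log\gamma^{-1}$.

Since $J(0)=0$,
$$\frac{c_\gamma}{\gamma^2}=\frac\theta{4\pi^2}\int\frac{\hat J^2\,d\xi}{\gamma^2+1-\hat J}=\frac1{2\pi}\log\frac1\gamma+C_K+o(1).\tag{11}$$
Indeed, on $|\xi|\le1$ the integrand differs from $(\gamma^2+|\xi|^2)^{-1}$ by $O(1+\gamma/(\gamma^2+|\xi|^2))$, and the last term has integral $o(1)$. On $|\xi|>1$ we use that $\hat J\to\hat K$ in $L^2$, by Parseval's identity.

### 4.3 Comparison of free energies

**Proposition 6.** *The Kac partition function $Z$ on $\mathbb T$ satisfies*
$$n^{-2}\log Z=\mathrm{const}+\tfrac12A\gamma^{-2}c_\gamma+n^{-2}\log\mathcal Z+\tilde O(\gamma).$$

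*Proof.* Let $Z_t$ be the Ising partition function with kernel $J_t$ and $\beta=1+c_t+\gamma^2A$.

**Step 1: a crude bound.** We claim that in this model, for each $p<\infty$,
$$\|(J_t\sigma)_x\|_{L^p}=\tilde O(\gamma).\tag{12}$$
By (3) and Griffiths' inequality, we may take $p=2$, $\beta=1+C\gamma^2\log\gamma^{-1}$ and constant $b=C\gamma^3$. The mean-field bound $M\le\tanh(\beta M+b)$ [T] gives $M=\tilde O(\gamma)$.

By Lemma 4(c), $G(x)=\langle\sigma_0\sigma_x\rangle$ satisfies $G\le\delta_0+\beta J_tG+bM$. Iterate this $k=\lceil N/\log\gamma^{-1}\rceil$ times, so that $\beta^k\le C$. By (2), $\sum_x(G(x)-M^2)\le M/b$. Therefore
$$(J_t^2G)(0)\le C\Big(\sum_{j=2}^{k+1}J_t^j(0)+kbM+M^2+\|J_t^{k+2}\|_\infty\frac Mb\Big)=\tilde O(\gamma^2),$$
which is (12).

**Step 2: changing the kernel.** Put $Q=1-\theta J_t$ and $H_x=\beta(J_t\sigma)_x+b_x$. Write $Q\sigma=\zeta+\rho$, where
$$\zeta_x=\sigma_x-\tanh H_x,\qquad\rho_x=\tanh H_x-\theta(J_t\sigma)_x .$$
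By (12), $\tau_x:=\langle\tanh^2H_x\rangle=\tilde O(\gamma^2)$ and $\|\rho_x\|_{L^2}=\tilde O(\gamma^3)$.

Conditioning on all spins except $\sigma_x$ gives, for any function $X$,
$$\langle\zeta_xX\rangle=\big\langle(1-\tanh^2H_x)\,\tfrac12(X|_{\sigma_x=1}-X|_{\sigma_x=-1})\big\rangle .$$
Apply this to the first two terms of $(Q\sigma)_x(Q\sigma)_y=(Q\sigma)_x\zeta_y+\zeta_x\rho_y+\rho_x\rho_y$. With the mean value theorem and (12), we obtain
$$\langle(Q\sigma)_x(Q\sigma)_y\rangle=Q(x-y)(1-\tau_y)+J_t(x-y)\big(\beta-\theta-\tau_y+\tilde O(\gamma^3)\big)+\langle\rho_x\rho_y\rangle.\tag{13}$$

Let $\dot J=J_1-J$ and $q=Q^{-2}\dot J$. By (9), $|\hat q|\le C+C\gamma/(\gamma^2+|\xi|^2)$ for $|\xi|\le1$, and $|\hat q|\le C|\hat J_1-\hat J|$ elsewhere. Thus
$$\|\hat q\|_\infty\le C/\gamma,\qquad\|q\|_2\le C\gamma.$$
Since $(qQ^2)(0)=0$, Cauchy–Schwarz shows that $q(0)$, $(qJ_t)(0)$ and $(qQ)(0)$ are $O(\gamma^2)$. Moreover,
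$$\dot c_t=\theta q(0)=(qQ)(0)+(qJ_t)(0)+O(\gamma^4).$$

Multiply (13) by $q(x-y)$ and sum. The error per site is $\tilde O(\gamma^3\|q\|_2\|J_t\|_2+\gamma^6\|\hat q\|_\infty)=\tilde O(\gamma^5)$. With $\tau$ the spatial average of $\tau_x$, we get
$$|\mathbb T|^{-1}\langle(\sigma,\dot J\sigma)\rangle=(qQ)(0)+(\beta-\theta)(qJ_t)(0)-\tau\dot c_t+\tilde O(\gamma^5).$$
Also $\langle\sigma_x(J_t\sigma)_x\rangle=\langle(J_t\sigma)_x\tanh H_x\rangle=\tau_x+\tilde O(\gamma^4)$. So the unknown quantity $\tau$ cancels in
$$\frac{\partial_t\log Z_t}{|\mathbb T|}=\frac{\langle\beta(\sigma,\dot J\sigma)+\dot c_t(\sigma,J_t\sigma)\rangle}{2|\mathbb T|}=\mathrm{const}+\tfrac12\gamma^2A\dot c_t+\tilde O(\gamma^5).$$
As $|\mathbb T|=n^2\gamma^{-4}$, it remains to prove the proposition with $Z_1,c_1$ in place of $Z,c_\gamma$.

**Step 3: the kernel $J_1$.** Put $r=1-(1-\theta)y_0=1+\tilde O(\gamma^4)$ and $\theta_1=\theta/r$. Direct algebra gives
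$$(1-\theta J_1)^{-1}=\frac{1-y_0}r\Big(1+\theta_1\gamma^2\big(\gamma^2(1-\theta_1)-\Delta\big)^{-1}\Big).$$
Since $\gamma^2(1-\theta_1)=\gamma^4(1+\tilde O(\gamma^2))$, it follows that
$$c_1=\gamma^2v-y_0+\tilde O(\gamma^4),\qquad\tilde\beta:=\frac\beta{1-y_0}=1+\gamma^2(v+A)+\tilde O(\gamma^4).$$
The Hubbard–Stratonovich transformation gives
$$Z_1=\mathrm{const}\cdot e^{-\tilde\beta y_0|\mathbb T|/2}\int\exp\Big(-\tfrac12(\varphi,(\gamma^2-\Delta)\varphi)+\sum_x\log\cosh\big(\gamma\tilde\beta^{1/2}\varphi_x+b_x\big)\Big)d\varphi .$$
By Taylor's formula, the exponent is $-S(\varphi)+\sum_x\tilde O(\gamma^6)(1+\varphi_x^6)$, where
$$S(\varphi)=\tfrac12(\varphi,-\Delta\varphi)+\gamma^4\sum_x\Big(\frac{\varphi_x^4}{12}-\frac{v+A}2\varphi_x^2-h_x\varphi_x\Big).$$

The sixth moment of $\varphi_x$ is $\tilde O(1)$ under the measure proportional to $e^{-S}$, by §4.1. The same holds under the exact integrand. There, given $\sigma$, the field $\gamma\varphi$ is Gaussian with mean $\tilde\beta^{1/2}Y\sigma$ and covariance $Y$, so (12) applies.

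Jensen's inequality in both directions therefore lets us drop the remainder, at a cost $\tilde O(\gamma^2)$ in $n^{-2}\log Z_1$. Finally,
$$n^{-2}\log\int e^{-S}=\mathrm{const}+\tfrac12Av+n^{-2}\log\mathcal Z.$$
Including the prefactor, the explicit term in $A$ is $\frac12A(v-\gamma^{-2}y_0)+\tilde O(\gamma^2)=\frac12A\gamma^{-2}c_1+\tilde O(\gamma^2)$. ∎

The free energy is convex in $h$ and in $A$. Its $h$-derivative $m_\gamma$ is concave, so the limit is continuously differentiable in $h>0$. Its $A$-derivative is $\frac12\gamma^{-2}(JG)(0)$. Thus Proposition 6 and (8) give, for constant $h>0$,
$$m_\gamma(A,h)\to m(A,h),\tag{14}$$
$$(JG)(0)\le c_\gamma+C\gamma^2\quad\text{on }\mathbb T.\tag{15}$$

## 5. Removing the field uniformly in $\gamma$

Divide $\mathbb T$ into $N\times N$ blocks $U_i$, $i\in(\mathbb Z/n\mathbb Z)^2$, and put $\Phi_i=\gamma^3\sum_{x\in U_i}\sigma_x$. Add Ising spins $s_i$, and multiply the Kac weight by $\exp(\kappa\sum_is_i\Phi_i)$.

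In this section $\langle\cdot\rangle$ is this ferromagnet, with $h\in(0,1]$ and $\kappa\in[0,1]$. The field acts only on the spins $\sigma_x$. We write $\mathsf m(A,h,\kappa)=\langle\Phi_0\rangle$, and a prime denotes $\partial_h$. All constants are uniform in $h$, $\kappa$, $n$ and $\gamma$.

Let $\bar G$ be the two-point function of the original Kac model on $\mathbb T$ with $h=2$. Fixing all $s_i=1$ shows, by Griffiths' inequality, that $\langle\sigma_x\sigma_y\rangle\le\bar G(x-y)$. This remains true after deleting any set of vertices. In all these models, (15) gives, for $x\in\mathbb T$,
$$e_x\le\bar e:=\beta(J\bar G)(0)+2\gamma^3\le c_\gamma+C\gamma^2 .$$
The divergent term $c_\gamma$ cancels in $\beta(1-\bar e)$. So we can fix $C_0>0$ with $\lambda:=1-C_0\gamma^2\le\beta(1-\bar e)$. Lemma 4(c) then gives, in each of these models,
$$\langle\sigma_x\sigma_y\rangle\ge\lambda\sum_zJ(x-z)\langle\sigma_z\sigma_y\rangle\qquad(x\in\mathbb T\text{ not deleted},\ y\ne x).\tag{16}$$
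Here and below, a correlation involving a deleted vertex is zero.

**Lemma 7.** *Put $g_k=(J^k\bar G)(0)$. Then $\sum_{k=1}^Ng_k\le C$ and $\langle\Phi_0^2\rangle\le C$.*

*Proof.* By (16) and $\bar G(0)=1$, we have $\bar G\ge\lambda J\bar G+(1-\bar e)\delta_0$. Hence $g_j\ge\lambda g_{j+1}+(1-\bar e)J^j(0)$. For $k\le N$, (10) and (15) give
$$\lambda^{k-1}g_k\le g_1-(1-\bar e)\sum_{j=1}^{k-1}\lambda^{j-1}J^j(0)\le c_\gamma-\sum_{j=1}^{k-1}J^j(0)+C\gamma^2\le C\gamma^2\Big(1+\log\frac Nk\Big).$$
Since $\lambda^N\ge c$, the first claim follows. By (10), $\langle\Phi_0^2\rangle\le C\gamma^{-2}g_N\le C$. ∎

**Proposition 8 (Harnack inequality).** *If the blocks $i,j$ are equal or adjacent, then*
$$\langle\Phi_i\Phi_j\rangle'\le C\,\partial_A\mathsf m .$$
*Moreover,*
$$\partial_\kappa\mathsf m=\langle s_0\Phi_0\rangle'\le C\kappa\,\partial_A\mathsf m .$$

*Proof.* We use random currents and the switching lemma [A], on the graph formed by $\mathbb T$, the auxiliary vertices and $\mathfrak g$. A current $\mathbf n$ has weight $w(\mathbf n)=\prod_e\mathcal J_e^{\mathbf n_e}/\mathbf n_e!$ and source set $\partial\mathbf n$. Put $Z_\emptyset=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n)$. For $o\in\mathbb T$ and $x,y\ne\mathfrak g$, define
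$$F_o(x,y)=Z_\emptyset^{-2}\sum_{\substack{\partial\mathbf n_1=\{\mathfrak g,x\}\triangle\{o\}\triangle\{y\}\\ \partial\mathbf n_2=\emptyset}}w(\mathbf n_1)w(\mathbf n_2)\,\mathbf 1[o\not\leftrightarrow\mathfrak g,\ x\leftrightarrow\mathfrak g,\ y\leftrightarrow o].$$
Connections are in $\mathbf n_1+\mathbf n_2$.

By switching, $\langle\sigma_o;\sigma_x\sigma_y\rangle$ is the same sum with only the condition $o\not\leftrightarrow\mathfrak g$. On that event, parity joins one of $x,y$ to $o$ and the other to $\mathfrak g$. So $F=\gamma^3\sum_{o\in\mathbb T}F_o$ satisfies
$$\langle\sigma_x\sigma_y\rangle'=F(x,y)+F(y,x).\tag{17}$$

Decomposing according to the cluster $\mathcal C$ of $o$, or the cluster $\mathcal D$ of $\mathfrak g$, gives
$$F_o(x,y)=\sum_{\mathcal C\not\ni\mathfrak g}\pi_y(\mathcal C)\langle\sigma_x\rangle_{\mathcal C^c}=\sum_{\mathcal D\not\ni o}\tilde\pi_x(\mathcal D)\langle\sigma_o\sigma_y\rangle_{\mathcal D^c}.\tag{18}$$
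Here $\pi_y(\mathcal C)\ge0$ is the normalised weight of pairs with sources $\{o\}\triangle\{y\}$ and $\emptyset$ in which the cluster of $o$ is $\mathcal C$. The weight $\tilde\pi_x$ is defined in the same way with sources $\{\mathfrak g,x\}$.

Let $x,y\in\mathbb T$. By (16) in $\mathcal C^c$,
$$\langle\sigma_x\rangle_{\mathcal C^c}\ge\lambda\big(1-\mathbf 1[x\in\mathcal C]\big)\sum_zJ(x-z)\langle\sigma_z\rangle_{\mathcal C^c}.$$
We bound the subtracted term. The quantity $\sum_{\mathcal C}\pi_y(\mathcal C)\mathbf 1[x\in\mathcal C]\langle\sigma_z\rangle_{\mathcal C^c}$ is the sum defining $F_o(z,y)$, with the extra condition $x\leftrightarrow o$. Decompose it according to $\mathcal D$, and switch the sources $o,x$ in $\mathcal D^c$. It becomes
$$\sum_{\mathcal D}\tilde\pi_z(\mathcal D)\langle\sigma_o\sigma_x\rangle_{\mathcal D^c}\langle\sigma_x\sigma_y\rangle_{\mathcal D^c}\le\bar G(x-y)F_o(z,x).$$
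Consequently,
$$F(x,y)\ge\lambda\sum_zJ(x-z)F(z,y)-\bar G(x-y)\sum_zJ(x-z)F(z,x).\tag{19}$$

Let $S_k=\sum_{x,y\in\mathbb T}J^k(x-y)F(x,y)$. Multiplying (19) by $J^k(x-y)$ and summing gives $\lambda S_{k+1}\le S_k+g_kS_1$. By Lemma 7, $S_N\le CS_1$.

By (17), $n^2\partial_A\mathsf m=\gamma^2S_1$. By (10) and invariance under block translations, $n^2\langle\Phi_i\Phi_j\rangle'\le C\gamma^2S_N$. This proves the first claim.

For the second, both $\partial_\kappa\mathsf m$ and $\langle s_0\Phi_0\rangle'$ equal $n^{-2}\partial_\kappa\partial_h$ of the log-partition function. The local field at $s_0$ is $\kappa\Phi_0$. Apply the upper bound of Lemma 4(c) at $s_0$ in each form of (18):
$$F(s_0,y)\le\kappa\gamma^3\sum_{x\in U_0}F(x,y),\qquad F(y,s_0)\le\kappa\gamma^3\sum_{x\in U_0}F(y,x).$$
Hence $\langle s_0\Phi_0\rangle'\le\kappa\langle\Phi_0^2\rangle'\le C\kappa\,\partial_A\mathsf m$. ∎

**Proposition 9.** *There is $\kappa_0>0$ such that, for $0<\kappa\le\kappa_0$ and all integers $1\le R\le n$,*
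$$\partial_h\mathsf m\le\frac4{h^2R^2}+\frac{CR}{\kappa^2\mathsf m^5}\,\partial_A\mathsf m .$$

*Proof.* Put $u_j=\langle s_0\Phi_j\rangle$. Lemma 4(c) and Lemma 7 give $u_j\le\kappa\langle\Phi_0\Phi_j\rangle\le C\kappa$ and $\mathsf m\le C$. In particular, $e_{s_0}=\kappa u_0\le\frac12$ for small $\kappa$. The lower bound of Lemma 4(c) and Griffiths' inequality then give
$$\langle s_0\rangle\ge\tfrac12\kappa\mathsf m,\qquad u_j\ge\langle s_0\rangle\mathsf m\ge\tfrac12\kappa\mathsf m^2 .$$

Apply Lemma 4(a) to $s_0\sigma_x$ and $s_0\sigma_y$, and sum over $x\in U_i$ and $y\in U_j$. For adjacent blocks, Proposition 8 gives
$$|(\log u_i)'-(\log u_j)'|\le\frac{\langle\Phi_i\Phi_j\rangle'}{u_iu_j}\le\frac{C\,\partial_A\mathsf m}{\kappa^2\mathsf m^4}.$$
Its second part bounds $(\log u_0)'$ by the same quantity. Summing along a path, we obtain for $j\in\{0,\dots,R-1\}^2$
$$\langle s_0\rangle\mathsf m'+\langle s_0;\Phi_j\rangle'\le u_j'\le\frac{CR}{\kappa\mathsf m^4}\,\partial_A\mathsf m .$$
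By GHS, each $\langle s_0;\Phi_j\rangle'$ is nonpositive. Their sum over all blocks is $\langle s_0\rangle''\ge-4\langle s_0\rangle/h^2$, by Lemma 4(b). Average over the $R^2$ values of $j$ and divide by $\langle s_0\rangle$. ∎

**Proposition 10.** *Fix $A\in\mathbb R$ and $m_0>0$. There are $C_1,h_*,\gamma_*>0$ such that, for all $0<h_0<h_*$ and $\gamma<\gamma_*$,*
$$m_\gamma(A,h_0)>m_0+8\sqrt{h_0}\quad\Longrightarrow\quad m^*_\gamma(A+C_1h_0^{1/8})\ge m_0 .$$

*Proof.* We use the constants for the interval $[A-1,A+1]$, and take $h_*$ so small that the argument stays inside it. Put $\kappa=h_0^{1/16}$ and fix $h_1\in(0,h_0)$. For large $n$,
$$\mathsf m(A,h_0,\kappa)\ge\mathsf m(A,h_0,0)>m_0+8\sqrt{h_0}.$$
Use Proposition 9 with $R=\lceil h^{-3/4}\rceil$ for $h\in[h_1,h_0]$. Lemma 5 applies with $k_1=4$ and $k_2=2C\kappa^{-2}m_0^{-5}$. Together with monotonicity in $A$, it gives
$$\mathsf m(A_1,h_1,\kappa)\ge m_0,\qquad A_1=A+8Cm_0^{-5}h_0^{1/8}.$$
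By Proposition 8, the function $r\mapsto\mathsf m(A_1+C(\kappa^2-r^2),h_1,r)$ is nonincreasing on $[0,\kappa]$. Hence $\mathsf m(A_1+Ch_0^{1/8},h_1,0)\ge m_0$. This is a statement about the original Kac model. Let $n\to\infty$ and then $h_1\downarrow0$. ∎

## 6. Proofs of Theorems 1 and 2

**Theorem 2(b).** The upper bound follows from $m^*_\gamma(A)\le m_\gamma(A,h)$ and (14).

For the lower bound, let $A'<A$ and $0<m_0<m^*(A')$. Fix $h_0<h_*$ so small that $m_0+8\sqrt{h_0}<m^*(A')$ and $A'+C_1h_0^{1/8}<A$. By (14), Proposition 10 applies at $A'$ for all small $\gamma$. It gives $m^*_\gamma(A)\ge m_0$. ∎

**Theorem 1.** Write $\beta_c(\gamma)=1+c_\gamma+\gamma^2A_c(\gamma)$. If $A>A_c$, Theorem 2(b) gives $m_\gamma^*(A)>0$ for small $\gamma$. Hence $\limsup A_c(\gamma)\le A_c$.

If $A<A_c$, then $m^*_\gamma(A)\to0$. By (7), $A-A_c(\gamma)\le\beta\,m_\gamma^*(A)^2$. Hence $\liminf A_c(\gamma)\ge A_c$. Now use (11). ∎

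**Theorem 2(a).** First let $f\ge0$. We recover its Laplace transform from the free energy in a sparse random field.

Let $f_j$, $j\in(\mathbb Z/n\mathbb Z)^2$, be the integer translates of $f$. For $\eta\in\{0,1\}^{n^2}$, let $\Psi(\eta)$ be the increase in the log-partition function when the field $h$ is replaced by $h+\sum_j\eta_jf_j$. All these fields are bounded by a constant $\bar h$. We define $\Psi$ for three models:

- the Kac model, written $\Psi^{\rm Kac}$;
- the lattice $\phi^4$ model, written $\Psi^{\rm lat}$;
- that lattice model pinned to zero on a grid of macroscopic spacing $L$, written $\Psi^L$.

The third is a product of half-Dirichlet squares.

By Proposition 6, $n^{-2}|\Psi^{\rm Kac}-\Psi^{\rm lat}|=\tilde O(\gamma)$. Pinning lowers magnetisations, so $\Psi^{\rm lat}-\Psi^L$ increases with the added field. It therefore lies between $0$ and its value for the constant field $\bar h$. By §4.1, uniformly in $\eta$,
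$$n^{-2}|\Psi^{\rm Kac}(\eta)-\Psi^L(\eta)|\le\varepsilon_L+o(1),\qquad\lim_{L\to\infty}\varepsilon_L=0.\tag{20}$$

In each model, the Griffiths and GHS inequalities bound the mixed second derivatives of $\Psi$. With $\mathbf 1_j$ the unit vectors, they give
$$0\le\Psi(\eta)-\sum_j\eta_j\Psi(\mathbf 1_j)\le\sum_{i\ne j}\eta_i\eta_j\langle\phi(f_i);\phi(f_j)\rangle_h .$$
By GHS, the sum of all these covariances is at most $C\langle\phi(1)\rangle_h/h\le Cn^2$, where $C$ now depends on $f$ and $h$. Averaging over independent Bernoulli$(p)$ variables $\eta_j$ gives
$$n^{-2}\sum_j\Psi(\mathbf 1_j)=(pn^2)^{-1}E\,\Psi(\eta)+O(p).\tag{21}$$

For the Kac model, the left side tends to $\log\langle e^{\phi_\gamma(f)}\rangle$ as $n\to\infty$.

For the pinned model, $0\le\Psi^L(\mathbf 1_j)\le\langle\phi(f)\rangle^{\rm lat}_{\bar h}\le C$. When $L$ is large, most $j$ are far from the grid. By §4.1, the left side of (21) therefore tends to $\log\mu_{A,h}(e^{\phi(f)})$ as $n\to\infty$, $\gamma\to0$ and $L\to\infty$, in that order. Combining (20) and (21), and then letting $p\downarrow0$, proves (a) for $f\ge0$.

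A general test function is $f_+-f_-$ with $f_\pm\ge0$ smooth and compactly supported. The entire functions $(s,t)\mapsto\langle e^{s\phi_\gamma(f_+)+t\phi_\gamma(f_-)}\rangle$ have nonnegative Taylor coefficients and converge for $s,t\ge0$. They are therefore locally bounded, and Vitali's theorem gives convergence everywhere. ∎

**Theorem 2(c).** For $f\ge0$, the Griffiths and GHS inequalities give
$$0\le\partial_h\log\langle e^{\phi_\gamma(f)}\rangle_h\le\partial_h\langle\phi_\gamma(f)\rangle_h$$
on the torus. Integrate from $h_1$ to $h$, let $n\to\infty$, and then let $h_1\downarrow0$:
$$0\le\log\langle e^{\phi_\gamma(f)}\rangle_h-\log\langle e^{\phi_\gamma(f)}\rangle^+\le C_f\big(m_\gamma(A,h)-m_\gamma^*(A)\big).$$
If $m^*$ is continuous at $A$, then by (14) and (b) the right side tends to $C_f(m(A,h)-m^*(A))$. This vanishes as $h\downarrow0$. Part (a) now proves the claim for $f\ge0$, and Vitali's theorem extends it as before.

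Finally, $m^*$ is nondecreasing and vanishes on $(-\infty,A_c)$. So it is continuous there and has at most countably many discontinuities. ∎
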